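\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\tX}{\widetilde X}
\newcommand{\bmu}{\boldsymbol\mu}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\wt}{wt}
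\DeclareMathOperator{\gr}{gr}

\title{On boundedness of $\Q$-Fano 3-folds in characteristic $p>5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\Q$-factorial terminal Fano 3-folds of Picard number one
form a bounded family in every characteristic $p>5$. The bounds for
their indices and anticanonical degrees do not depend on $p$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The minimal model program for 3-folds works in every characteristic
$p>5$ \cite{HX,BW}. When the canonical class is not pseudo-effective, it
ends with a conic bundle, a del Pezzo fibration or a $\Q$-Fano 3-fold. We
show that the varieties of the last kind form a bounded family
(Theorem~\ref{main}). The ground field $k$ is always algebraically closed
of characteristic $p>5$.

\begin{definition}
A \emph{$\Q$-Fano 3-fold} is a projective $\Q$-factorial terminal 3-fold
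$X$ of Picard number one with $-K_X$ ample. Its \emph{Gorenstein index}
$r(X)$ is the least $n>0$ for which $nK_X$ is Cartier. Its \emph{Fano
index} is the largest integer dividing $K_X$ in the Weil divisor class
group.
\end{definition}

Over $\C$, boundedness of $\Q$-Fano 3-folds is a theorem of Kawamata
\cite{Ka}. It is a basic case of the Borisov--Alexeev--Borisov conjecture,
which Birkar proved in characteristic zero \cite{Bi}. In positive
characteristic, smooth Fano 3-folds have been classified (see \cite{Ta2}
and the references there). For $p>5$, Das bounded the anticanonical
volumes of 3-folds which carry a klt Calabi--Yau boundary with
coefficients in a fixed DCC set \cite{Das}. Sato proved boundedness of weak
Fano 3-folds of fixed Gorenstein index, assuming the existence of a
suitable boundary and the vanishing of certain cohomology groups
\cite{Sat}. Recently J.~Liu \cite{Liu} and X.~Jiang \cite{Ji} proved the
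conjecture for 3-folds when $p$ exceeds an unspecified constant.

Our result covers all $p>5$. It assumes nothing about the index,
complements, vanishing theorems or Frobenius splitting.

\begin{thm}\label{main}
There is a positive integer $N$, independent of $k$ and $p$, such that the
following hold for every $\Q$-Fano $3$-fold $X$ over $k$.
\begin{enumerate}
\item The Gorenstein index, the Fano index and $(-K_X)^3$ are at most $N$.
\item The divisor $-NK_X$ is Cartier and very ample.
\end{enumerate}
Moreover, all $\Q$-Fano $3$-folds of characteristic $p>5$ are geometric
fibres of a single projective morphism of schemes of finite type over
$\Z[1/30]$.
\end{thm}

As in \cite{Ka}, we combine Reid's Riemann--Roch formula with Bogomolov's
inequality. Kawamata's argument uses $\chi(\Oh_X)=1$ and
$-K_X\cdot c_2(X)>0$, and neither is available to us. We control the
failure of both by one number $\tau$, which measures the instability of
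the cotangent sheaf. The periodic part of the Riemann--Roch formula has a
positivity property, so that a point of large index forces some divisor
of degree at most $4\tau$ to have many sections
(Proposition~\ref{fourier}). On the other hand, $X$ is covered by curves
of degree at most $14/\tau$. These curves, and a lower bound for the
degree of a pencil (Proposition~\ref{pencil}), limit the number of
sections. Comparing the two estimates bounds the index.

The facts which we need about terminal points, whose index may be
divisible by $p$, are proved in the appendix. Pencils, and the local
Riemann--Roch terms at such points, also play a role in \cite{Ji}. We use
no results from \cite{Liu} or \cite{Ji}.

The letter $C$ denotes a positive absolute constant, which may change from
one occurrence to the next. A quantity is \emph{bounded} if its absolute
value is at most such a constant.

\section{Preliminaries}

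Let $X$ be a $\Q$-Fano 3-fold with smooth locus $U$. We put
\[
H=-K_X,\qquad V=H^3 .
\]
The \emph{degree} of a Weil divisor $L$ is defined by $L\equiv(\deg L)H$.
In this section we set up the Riemann--Roch formula and a lower bound for
$c_2$. We start with known results.

\begin{thm}\label{known}
\begin{enumerate}
\item The singularities of $X$ are isolated and rational, and $\Oh_X(L)$ is
Cohen--Macaulay for every Weil divisor $L$ \cite{HW,ABL,BK}. In particular,
$h^i(L)=h^{3-i}(K_X-L)$ and $H^1(X,L)=H^1(U,L)$.
\item There is a projective resolution $\pi\colon\tX\to X$ which is an
isomorphism over $U$ \cite{CP}.
\item Every resolution of $X$ has $H^1(W\Oh)\otimes\Q=0$ \cite{GNT}. Hence
its Albanese variety is trivial, and algebraically equivalent divisors on
it are linearly equivalent.
\end{enumerate}
\end{thm}

Let $P\in X$ be a closed point, and let $r=r_P$ be the Cartier index of
$K_X$ at $P$. A generator of $\Oh_X(rH)_P$ makes
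\[
R=\bigoplus_{j\in\Z/r}R_j,\qquad R_j=\Oh_X(jH)_P ,
\]
a local ring, the \emph{index one cover}. Elements of $R_j$ are said to
have \emph{weight} $j$. The next theorem is proved in the appendix.

\begin{thm}\label{local}
For a suitable generator the following hold.
\begin{enumerate}
\item The maximal ideal of $R$ is generated by elements $x_1,x_2,x_3,x_4$
of weights $a,-a,1,e$, and $\widehat R=k[[x_1,\dots,x_4]]/(f)$ with $f$ of
weight $e$. Here $a=a_P$ is prime to $r$, and either $e=0$ or
$(r,e)=(4,2)$. If $r>1$, then $x_1,x_2,x_3$ is a system of parameters.
\item The ring $\Oh_{X,P}$ is $F$-pure.
\item Every Weil divisor is linearly equivalent near $P$ to a multiple of
$H$.
\end{enumerate}
\end{thm}

We deduce Reid's formula \cite{Re} in the form in which it will be used.
Put $\kappa=c_2(\tX)\cdot\pi^*H$.

\begin{thm}\label{RR}
For $m\ge0$ we have
\[
\chi(mH)=\frac{m(m+1)(2m+1)}{12}V+\frac{2m+1}{24}\kappa+\phi(m),
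\]
where
\[
\phi(m)=\sum_P\ \sum_{0\ne c\in\Z/r_P}w_{P,c}
\sum_{|j|\le m}\cos\frac{2\pi cj}{r_P},
\qquad
w_{P,c}\ge\frac1{8r_P\sin^2(\pi a_Pc/r_P)} .
\]
\end{thm}

\begin{proof}
Consider the Grothendieck group of finitely generated graded modules $\G$
over $\cR=\bigoplus_{m\in\Z}\Oh_X(mH)$, and let $\Theta$ be the shift of the
grading. Over $U$ these modules are the same as coherent sheaves, and
$\Theta$ is the twist by a line bundle. So $(1-\Theta)^4[\G]$ vanishes over
$U$, and it is a combination of modules supported at the singular points.
Such a module is a sum of graded modules of finite length over the index
one covers. It follows that
\[
\chi(\G_m)=(\text{a polynomial in }m)+\sum_{\zeta\ne1}c_\zeta(\G)\zeta^{-m},
\]
where $\zeta$ runs over finitely many roots of unity.

Fix $\zeta\ne1$. For a point $P$ with $\zeta^{r_P}=1$, let $J$ be the list of
those $x_i$ with $\zeta^{\wt x_i}\ne1$. It contains $x_1,x_2,x_3$. We regard
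$\G_P$ as a graded $R$-module. Its Koszul homology $H_i(J;\G_P)$ has finite
length, and we put
\[
c'_\zeta(\G)=\sum_{P:\ \zeta^{r_P}=1}
\frac{\sum_{i,j}(-1)^i\zeta^j\dim H_i(J;\G_P)_j}
{r_P\prod_{x\in J}(1-\zeta^{\wt x})} .
\]
Both $c_\zeta$ and $c'_\zeta$ are additive, and $\Theta$ multiplies both by
the same number different from $1$. They agree on modules supported at
points. Hence they are equal. By Theorem~\ref{local}(1), the contribution
of $P$ to $c'_\zeta(\cR)$ is
\[
\frac{n}{r_P(1-\zeta^a)(1-\zeta^{-a})(1-\zeta)},
\]
where $n=1$ if $\zeta^e\ne1$, and $n=\dim R/(x_1,x_2,x_3)\ge1$ if
$\zeta^e=1$. For $\zeta=\exp(2\sqrt{-1}\,\theta)$ we have
\[
\operatorname{Re}\frac{\zeta^{-m}}{1-\zeta}
=\frac{\sin(2m+1)\theta}{2\sin\theta},
\]
which is $\frac12\sum_{|j|\le m}\cos2j\theta$ when $m\ge0$. Thus the periodic
part of $\chi(mH)$ is $\phi(m)$, and it changes sign under $m\mapsto-1-m$.

The Riemann--Roch theorem on $\tX$, applied to multiples of $r(X)\pi^*H$,
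determines the polynomial part up to its constant term. By Serre duality
the polynomial part also changes sign under $m\mapsto-1-m$. This determines
the constant term.
\end{proof}

\begin{definition}
A \emph{covering family} consists of a smooth projective family $Z\to T$
of connected curves over a smooth irreducible affine surface, and a
dominant morphism $u\colon Z\to X$. Its \emph{degree} is $u^*H\cdot Z_t$. It
is \emph{pinned at} $P\in X$ if there is a section $\sigma\colon T\to Z$ with
$u(\sigma(T))=\{P\}$.
\end{definition}

We always shrink $T$ so that $u$ is quasi-finite at the generic point of
each $Z_t$. Then the members lying over any curve of $T$ sweep out a
surface in $X$.

If a dense subset of $X$ is covered by curves of $H$-degree at most
$\delta$, then there is a covering family of degree at most $\delta$. If the
curves are rational, we may take $Z=T\times\PP^1$. If the general member of
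a covering family meets the finite set $X\setminus U$, then the family
becomes pinned after a base change. Otherwise its degree is a positive
integer.

For a torsion free sheaf $\E$ of rank $\rho$ on $\tX$, we use the slope
\[
\mu(\E)=\frac{c_1(\E)\cdot(\pi^*H)^2}{\rho V}.
\]
It depends only on $\E|_U$. We put
$L_{\max}(\E)=\lim_e p^{-e}\mu_{\max}(\Fr^{e*}\E)$, where $\Fr$ is the
Frobenius morphism, and define $L_{\min}(\E)$ in the same way.

\begin{thm}[{\cite[Corollary 6.2 and Theorem 5.1]{La}}]\label{langer}
\leavevmode
\begin{enumerate}
\item Both $L_{\max}(\E)-\mu_{\max}(\E)$ and $\mu_{\min}(\E)-L_{\min}(\E)$ are
at most $\frac{\rho-1}{p}\max\{L_{\max}(\Omega^1_{\tX}),0\}$.
\item We have
\[
\bigl(2\rho c_2(\E)-(\rho-1)c_1(\E)^2\bigr)\cdot\pi^*H\ge
-\rho^2V\bigl(L_{\max}(\E)-\mu(\E)\bigr)\bigl(\mu(\E)-L_{\min}(\E)\bigr).
\]
\end{enumerate}
\end{thm}

We put
\[
\tau=\max\{1,\mu_{\max}(\Omega^1_{\tX})\}.
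\]
In the second part of the next proposition we follow Miyaoka's method of
applying bend and break to the quotient by a foliation.

\begin{prop}\label{tau}
\begin{enumerate}
\item $\kappa\ge-12\tau^2V$.
\item There is a covering family $T\times\PP^1\to X$ of degree at most
$14/\tau$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of $(1)$]
Take $\E=\Omega^1_{\tX}$, which has slope $-1/3$. As $p\ge7$,
Theorem~\ref{langer}(1) gives $L_{\max}\le7\tau/5$. Hence
$L_{\max}-\mu\le2\tau$ and $\mu-L_{\min}\le2(L_{\max}-\mu)\le4\tau$. Now
Theorem~\ref{langer}(2) gives $6\kappa-2V\ge-72\tau^2V$.
\end{proof}

\begin{proof}[Proof of $(2)$]
We use bend and break in the following form \cite{MM}, \cite[II.5.8]{Ko}.
Let $A$ be an ample $\Q$-divisor on a normal projective 3-fold $Y$, and let
$\Gamma$ be a curve in the smooth locus with $K_Y\cdot\Gamma<0$. Then every
point of $\Gamma$ lies on a rational curve of $A$-degree at most
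$6(A\cdot\Gamma)/(-K_Y\cdot\Gamma)$. We apply this to general complete
intersection curves. Taking $Y=X$ settles the case $\tau=1$.

Let $\tau>1$. Then $\mu_{\min}(T_{\tX})=-\tau$. The maximal destabilizing
subsheaf $\F\subset T_{\tX}$ has rank $1$ or $2$, and $\mu(\F)\ge\tau/2$. We
claim that $\F$ is closed under brackets and $p$-th powers. If the rank is
$1$, this holds because $p\mu(\F)>\mu_{\max}(T_{\tX}/\F)$. If the rank is $2$,
then $T_{\tX}/\F$ has slope $-\tau$, while $\mu(\det\F)>0$ and
\[
\mu_{\min}(\Fr^*\F)\ge pL_{\min}(\F)\ge p\tau/2-7\tau/5>0 .
\]
So the maps from $\wedge^2\F$ and $\Fr^*\F$ to $T_{\tX}/\F$ vanish, as claimed.

Let $h\colon X\to Y$ be the quotient by this foliation. The relative
Frobenius morphism factors as $X\to Y\to X^{(p)}$, and
$h^*K_Y\sim K_X-(p-1)\pi_*c_1(\F)$ \cite{Ek}. Let $A$ be the pull-back of
$H^{(p)}$ to $Y$, so that $h^*A\equiv pH$. Then
\[
-K_Y\cdot\Gamma\ge\frac{(p-1)\tau}{2p}A\cdot\Gamma
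\ge\frac{3\tau}{7}A\cdot\Gamma .
\]
Thus $Y$ is covered by rational curves of $A$-degree at most $14/\tau$. Their
images cover $X^{(p)}$, which is isomorphic to $X$ as a scheme.
\end{proof}

\section{Boundedness of $\Q$-Fano 3-folds}

In this section we prove Theorem~\ref{main}. We keep the notation of
Section 1. The first step is to show that a divisor which moves cannot be
very small compared with $-K_X$.

\begin{prop}\label{pencil}
There is an absolute constant $s_0>0$ such that $\deg L\ge s_0$ for every
Weil divisor $L$ with $h^0(L)\ge2$.
\end{prop}

We need a fact about surfaces over the imperfect field $K=k(\PP^1)$.

\begin{lemma}\label{alpha}
There is an absolute constant $0<\alpha\le1$ with the following property.
Let $F$ be a regular projective surface over $K$ with $H^0(\Oh_F)=K$ and
$-K_F$ nef and big. Then $(F,\alpha D)$ is log canonical for every effective
$\Q$-divisor $D\equiv-K_F$.
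\end{lemma}

\begin{proof}
The anticanonical model of $F$ exists by \cite{Ta1}, and $K_F+\alpha D$ is
pulled back from it. It is a del Pezzo surface with canonical
singularities. By \cite{BT}, since $p\ge5$, its base change to $\overline K$
is again normal with canonical singularities. Moreover, a pair which is
log canonical over $\overline K$ is log canonical over $K$ \cite{BT}. Taking
the minimal resolution, we are reduced to a smooth weak del Pezzo surface
over an algebraically closed field. These surfaces are bounded over $\Z$,
so the multiplicities of $D$ are bounded. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pencil}]
Choose a pencil in $|L|$ and a resolution $g\colon W\to X$ on which it
defines a morphism. By Theorem~\ref{known}(3), its Stein factorization is
a morphism $W\to\PP^1$. Let $S$ be the image in $X$ of a general fibre
$S_W$, and put $s=\deg S\le\deg L$. We assume that $s<1$ and that
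$\epsilon=s/(1-s)$ satisfies $2\epsilon/\alpha<1/3$, and derive a
contradiction.

Write
\[
K_W=g^*K_X+\sum a_iE_i,\qquad g^*S=S_W+\sum m_iE_i ,
\]
where $a_i>0$ and $m_i\ge0$. Let $S_K\subset X_K$ be the generic member of
the pencil. Let $F$ be the minimal resolution of its normalization. The
generic fibre of $W\to\PP^1$ dominates $F$. Let $G$ and $B$ be the
push-forwards to $F$ of the restrictions of $\sum m_iE_i$ and
$\sum(m_i-a_i)E_i$ to this generic fibre. By adjunction,
\[
G\equiv sH|_F,\qquad K_F+B\equiv(K_X+S)|_F\equiv-(1-s)H|_F .
\]
The variety $X_K$ is smooth in codimension two, so the image of $B$ on the
normalization of $S_K$ is the conductor. As $F$ is the minimal resolution,
we get $B\ge0$. Thus, with $D=B+G/\epsilon$,
\begin{equation}\label{surf}
D\equiv-K_F,\qquad 0\le B\le G\le\epsilon D,\qquad
G\text{ is nef and big}.
\end{equation}
Since $S$ is ample, the pencil has a base curve. The $m_i$ over its generic
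point are integers, and so $G$ has a coefficient which is at least $1$.

Run the minimal model program for $F$ \cite{Ta1}. We obtain
$F=F_n\to\dots\to F_0$, where each morphism is the blow-up of a closed
point of a regular surface. Either $-K_{F_0}$ is ample, or $F_0$ is a conic
bundle of Picard number two. The push-forwards $B_i,G_i,D_i$ to $F_i$ again
satisfy \eqref{surf}.

Suppose that a curve $\Gamma\subset F_i$ has $d:=K_{F_i}\cdot\Gamma>0$, and let
$b$ be its coefficient in $B_i$. Then
$-d\ge B_i\cdot\Gamma\ge b\,\Gamma^2$. The integer $d$ is a multiple of
$h^0(\Oh_\Gamma)$, so $d+\Gamma^2=-2\chi(\Oh_\Gamma)\ge-2d$. Therefore
\begin{equation}\label{third}
\Gamma^2<0\quad\text{and}\quad b\ge1/3 .
\end{equation}

If $F_0$ is a conic bundle, a curve of negative square on it is
horizontal. Its coefficient in $D_0$ is then at most $2$, and so its
coefficient in $B_0$ is at most $2\epsilon<1/3$. By \eqref{third},
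$-K_{F_0}$ is nef in both cases.

Suppose that $-K_{F_i}$ is nef. It is big by \eqref{surf}. By
Lemma~\ref{alpha}, $D_i$ has order at most $2/\alpha$ at every point, so $G_i$
has order less than $1/3$ at every point. If $i<n$, then $G_{i+1}$ is nef,
hence at most the pull-back of $G_i$. So all coefficients of $G_{i+1}$ and
$B_{i+1}$ are less than $1/3$, and $-K_{F_{i+1}}$ is nef by \eqref{third}. By
induction, all coefficients of $G$ are less than $1/3$. This is a
contradiction.
\end{proof}

Let $\eta$ be the least degree of a covering family. Note that
$\eta\ge1/r(X)$.

\begin{cor}\label{sections}
If $L$ is a Weil divisor of degree $\ell\ge0$, then
\[
h^0(L)\le3+\ell/s_0+\ell^2V/\eta+\ell^3V .
\]
The last term can be replaced by $\ell^3V/7$, unless the map defined by
$|L|$ is generically finite and separable onto its image.
\end{cor}

\begin{proof}
We may assume $h=h^0(L)\ge2$. Let $A$ be the free part of $|L|$ on a
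resolution, and let $Y\subset\PP^{h-1}$ be the image. Then
$\deg Y\ge h-\dim Y$. If $\dim Y=1$, then $\ell\ge(h-1)s_0$ by
Theorem~\ref{known}(3) and Proposition~\ref{pencil}. If $\dim Y=2$, then
$\ell^2V\ge H\cdot A^2\ge(h-2)\eta$. If $\dim Y=3$ and the map has degree
$d$, then $\ell^3V\ge A^3\ge d(h-3)$. In the inseparable case $d\ge p\ge7$.
\end{proof}

The quantity which we shall estimate from both sides is the following.

\begin{definition}
$M=\max\{h^0(L)\mid L\text{ is a Weil divisor with }\deg L\le4\tau\}$.
\end{definition}

\begin{lemma}\label{frob}
\begin{enumerate}
\item If $D$ is an ample Weil divisor, then
\[
h^1(-D)\le3M\cdot\#\{e\ge1\mid p^e\deg D\le\tau\}.
\]
In particular, $\sum_{m\ge0}h^2(mH)\le\tau M/2$.
\item For every $n\ge1$,
\[
\sum_{m=0}^{n-1}h^0(mH)\ge\frac{n^2(n^2-1-12\tau^2)}{24}V-\frac{\tau M}2 .
\]
\item $\tau^3V\le3M$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of $(1)$]
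On $U$ we have the usual exact sequence
\[
0\to\Oh(-D)\to\Fr_*\Oh(-pD)\to\Fr_*\bigl(\Omega^1(-pD)\bigr).
\]
It gives $h^1(-D)\le h^1(-pD)+h^0(U,\Omega^1(-pD))$. By duality and Serre
vanishing, $h^1(-p^eD)=0$ for $e\gg0$. Hence
\[
h^1(-D)\le\sum_{e\ge1}h^0(U,\Omega^1(-p^eD)).
\]
The $e$-th term vanishes if $p^e\deg D>\tau$. In any case, the subsheaf of
$\Omega^1(-p^eD)$ generated by global sections has rank at most $3$ and
degree at most $3\tau$. It has a filtration whose quotients are torsion
free of rank one and have nonzero sections. Their degrees lie in
$[0,3\tau]$, so the $e$-th term is at most $3M$. Finally,
$h^2(mH)=h^1(-(m+1)H)$ and $\sum_{e\ge1}\tau/p^e\le\tau/6$.
\end{proof}

\begin{proof}[Proof of $(2)$ and $(3)$]
For an even function $G$ on $\Z$ with finite support, put
$\widehat G(t)=\sum_jG(j)\cos2\pi jt$. By Theorem~\ref{RR},
\begin{equation}\label{test}
\sum_{m\ge0}\bigl(G(m)-G(m+1)\bigr)\phi(m)
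=\sum_{P,c}w_{P,c}\,\widehat G(c/r_P).
\end{equation}
Take $G_n(j)=\max\{1-|j|/n,0\}$. Then $\widehat G_n$ is the Fej\'er kernel,
which is nonnegative. Hence $\sum_{m<n}\phi(m)\ge0$. Summing the
Riemann--Roch formula, we get
\[
\sum_{m=0}^{n-1}\bigl(h^0(mH)+h^2(mH)\bigr)\ge
\frac{n^2(n^2-1)V+n^2\kappa}{24}.
\]
Now (2) follows from (1) and Proposition~\ref{tau}(1). For
$n=\lceil4\tau\rceil$ it gives $n^2\tau^2V/8\le nM+\tau M/2\le9nM/8$, whence
(3).
\end{proof}

A different test function in \eqref{test} detects a single singular point.

\begin{prop}\label{fourier}
Let $P\in X$, and let $c,d$ be positive integers with
$a_Pc\equiv\pm d\not\equiv0\pmod{r_P}$. Then
\[
\frac{r_P}{d^2}\le CM\left(\frac1\tau+\frac c{r_P}\right).
\]
In particular, $r_P\le CM$ for every $P$.
\end{prop}

\begin{proof}
Put $n=\lceil4\tau\rceil$ and $t=c/r_P$, and take
\[
G(j)=G_n(j)\,(1+2\pi nt+\cos2\pi jt).
\]
Then $\widehat G$ is a positive combination of translates of
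$\widehat G_n$. Hence $\widehat G\ge0$ and
$\widehat G(t)\ge\widehat G_n(0)/2=n/2$. For $0\le m<n$, the difference
$G(m)-G(m+1)$ equals
\[
\frac{1+2\pi nt+\cos2\pi mt}{n}
+G_n(m+1)\bigl(\cos2\pi mt-\cos2\pi(m+1)t\bigr),
\]
so it lies in $[0,2/n+4\pi t]$. Thus \eqref{test} gives
\[
\frac n2\,w_{P,c}\le\left(\frac2n+4\pi t\right)
\sum_{m=0}^{n-1}\max\{\phi(m),0\}.
\]
By Theorem~\ref{RR} and Proposition~\ref{tau}(1),
\[
\phi(m)\le h^0(mH)+h^2(mH)+(2m+1)\tau^2V/2 .
\]
So the last sum is at most $nM+\tau M/2+n^2\tau^2V/2\le CnM$ by
Lemma~\ref{frob}. Since $w_{P,c}\ge r_P/(8\pi^2d^2)$, the inequality follows.
For the last assertion we may assume $r_P>1$, and we take $d=1$ and
$c<r_P$.
\end{proof}

Next we bound $M$ from above. There are two cases, according to whether or
not the curves of small degree pass through a fixed point.

\begin{prop}\label{pinned}
Assume that a covering family of degree at most $14/\tau$ is pinned at $P$.
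Put $r=r_P$.
\begin{enumerate}
\item If $r\le4$, then $M\le C$.
\item If $r\ge5$, then there are positive integers $c,d$ with
$a_Pc\equiv\pm d\pmod r$ and
\[
M\le C\left(1+\frac r{\max\{c,d\}}\right).
\]
\item $M\le C\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be the index one cover at $P$. For homogeneous $g\in R$ we have
$g^r\in\Oh_{X,P}$, and we put
\[
v(g)=\frac1r\ord_{\sigma(T)}(u^*g^r),\qquad
v_t(g)=\frac1r\ord_{\sigma(t)}(u^*g^r|_{Z_t}).
\]
The value $\infty$ is allowed. Both functions are additive on products and
satisfy the ultrametric inequality on each $R_j$, and $v\le v_t$. The
finite values of $v$ on $R_j$ lie in a single coset of $\Z$.

Let $\deg L\le4\tau$. By Theorem~\ref{local}(3) we may identify $\Oh_X(L)_P$
with some $R_j$. Since $u^*L\cdot Z_t\le56$, a nonzero section
$g\in H^0(L)$ satisfies
\begin{equation}\label{vanish}
v_t(g)>56\ \Longrightarrow\ \text{the divisor of $g$ contains }u(Z_t).
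\end{equation}
In particular, $H^0(L)$ injects into $\overline R_j=R_j/\{v>56\}$. This space
is spanned by the monomials in $x_1,\dots,x_4$ of weight $j$ with $v\le56$.
As $v(x_i)\ge1/r$, we get (1).

Let $r\ge5$. The elements $x_4$ and $x_1x_2$ have weight $0$, so
$v(x_4)\ge1$ and $v(x_1)+v(x_2)\ge1$. After interchanging $x_1$ and $x_2$ if
necessary, we have $v(x_2)\ge1/2$. Divide the monomials above into blocks
according to their value and the exponents of $x_2$ and $x_4$. The number
of blocks is bounded. Let $c,d$ be the least positive integers such that
$y=x_1^c$ and $z=x_3^d$ have the same weight and the same value. Each block
has the form
\[
\{g_0\,y^iz^{n-i}\mid0\le i\le n\}
\]
for some monomial $g_0$. Here $nv(y)\le56$ and
$v(y)=v(z)\ge\max\{c,d\}/r$. This proves (2).

For (3) we may again assume $r\ge5$. The rational function $u^*(y/z)$ has
order $0$ along $\sigma(T)$. After shrinking $T$, it is regular along
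$\sigma(T)$ and restricts to a function $\lambda$ on $T$. If
$\lambda(t)=\lambda_0$, then $v_t(y-\lambda_0z)\ge1$. For $\lambda_0\in k$,
consider in each block the multiples of $g_0$ by binary forms of degree
$n$ which are divisible by $(y-\lambda_0z)^{57}$. Together they span a
subspace of $\overline R_j$ of bounded codimension. By \eqref{vanish}, the
sections of $L$ which lie in this subspace vanish on $u(Z_t)$ for all
$t\in\lambda^{-1}(\lambda_0)$.

If $\lambda$ is constant, this gives $h^0(L)\le C$. Otherwise, each component
of a fibre of $\lambda$ gives a surface in $X$. These surfaces form an
algebraic family with dense union. By Theorem~\ref{known}(3) one of them,
say $S$, has $h^0(S)\ge2$, and so $\deg S\ge s_0$. We have shown that
\[
h^0(L)\le C+h^0(L-S)\quad\text{whenever }\deg L\le4\tau .
\]
Iterating, we get $h^0(L)\le C(1+4\tau/s_0)$.
\end{proof}

In the other case we propagate multiplicities along rational curves, as in
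the arguments of Campana, Nadel and Koll\'ar--Miyaoka--Mori (see
\cite[V.2]{Ko}). Our curves need not be free, so we first have to control
the restriction of $\Omega^1$ to them.

\begin{prop}\label{unpinned}
Assume that no covering family of degree at most $14/\tau$ is pinned. Then
$M\le C$.
\end{prop}

\begin{proof}
Let $u\colon T\times\PP^1\to X$ be the family of Proposition~\ref{tau}(2).
Write $\delta$ for its degree and $u_t\colon\PP^1\to\Gamma_t\subset X$ for its
members. We may assume that all $\Gamma_t$ lie in $U$. Hence
$1\le\delta\le14$ and $\tau\le14$. A covering family of degree less than $1$
would become pinned after a base change, so $\eta\ge1$. By
Corollary~\ref{sections}, $M\le C(1+V)$. It remains to bound $V$.

\smallskip
\emph{Step 1.} Suppose that none of the systems $|mH|$ with $m<n$ defines a
generically finite separable map. By Lemma~\ref{frob}(2) and
Corollary~\ref{sections},
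\[
\frac{n^2(n^2-1-12\tau^2)}{24}V\le
3n+\frac{n^2}{s_0}+n^3V+\frac{n^4}{28}V+C(1+V).
\]
If $n$ is a sufficiently large absolute constant, this bounds $V$. So we
may assume that $|mH|$ defines a generically finite separable map for some
bounded $m$.

The forms $g^2d(g'/g)$, with $g,g'\in H^0(mH)$, then generate $\Omega^1(2mH)$
at the generic point. After shrinking $T$, every line bundle summand of
$u_t^*\Omega^1$ has degree at least $-2m\delta$. The three degrees add up to
$-\delta$. Hence each is at most $b:=4m\delta$, which is bounded.

\smallskip
\emph{Step 2.} Let $D\in|qH|$ and $x\in\Gamma_t$. Let $j$ be the least
multiplicity of $D$ at a closed point of $\Gamma_t$. The terms of order $j$
in the Taylor expansion of an equation of $D$ give a nonzero section of
$u_t^*(\operatorname{Sym}^j\Omega^1(qH))$. It vanishes to order at least
$\mult_xD-j$ at a point over $x$. The summands of this bundle have degree at
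most $jb+q\delta$. Therefore
\begin{equation}\label{propagate}
\mult_xD\le(b+1)j+q\delta .
\end{equation}

\smallskip
\emph{Step 3.} We claim that some member $\Gamma_0$ meets $\Gamma_t$ for
infinitely many $t$. Take an irreducible curve $B\subset T$, and let $S$ be
the closure of $u(B\times\PP^1)$. Since $S$ is ample, $u^{-1}(S)$ has a
component $S'$ which dominates $T$. It is a surface, and it contains only
finitely many fibres $\{t\}\times\PP^1$. If $\dim u(S')\le1$, then some point
lies on infinitely many members, and the claim follows. Otherwise $u(S')$
contains a dense open subset of $S$, and we take for $\Gamma_0$ the member
over a general point of $B$.

The members which meet $\Gamma_0$ thus cover a dense subset of a surface
$S_0$. Fix $x\in\Gamma_0$. For large and divisible $q$, there is $D\in|qH|$
with $\mult_xD\ge qV^{1/3}/2$. Let $j_0$ be the coefficient of $S_0$ in $D$.
For general $t$ the number $\deg u_t^*S_0$ is a positive integer, so
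$j_0\le\deg u_t^*D=q\delta$. Apply \eqref{propagate} to a member which joins a
general point of $S_0$ to $\Gamma_0$, and then to $\Gamma_0$. We get
\[
\mult_xD\le\bigl((b+1)^2+(b+1)+1\bigr)q\delta .
\]
Hence $V$ is bounded.
\end{proof}

We now compare the upper and lower estimates.

\begin{cor}\label{numbers}
The numbers $M$, $r(X)$, $\tau$, $V$, $\kappa$ and $h^i(\Oh_X)$ are bounded.
\end{cor}

\begin{proof}
We first bound $M$. By Propositions~\ref{unpinned} and~\ref{pinned}(1), we
may assume that we are in the situation of Proposition~\ref{pinned}(2). We
may also assume that $M$ exceeds any given absolute constant. Then
\[
M\le Cr/\max\{c,d\}.
\]
Since $r\le CM$ by Proposition~\ref{fourier}, both $c$ and $d$ are bounded.
Since $M\le Cr$, we may assume $r>d$. Now Proposition~\ref{fourier} and
Proposition~\ref{pinned}(3) give
\[
r\le C\left(\frac M\tau+\frac Mr\right)\le C .
\]
Thus $M$ is bounded.

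By Proposition~\ref{fourier}, every $r_P$ is bounded, and hence so is their
least common multiple $r(X)$. By Proposition~\ref{tau}(2) we have
$1/r(X)\le14/\tau$, so $\tau$ is bounded. By Lemma~\ref{frob}, $V$ and
$h^2(\Oh_X)$ are bounded. Finally $h^3(\Oh_X)=0$, and
\[
-\frac{\tau^2V}2\le\frac\kappa{24}\le\frac\kappa{24}+\phi(0)
=1-h^1(\Oh_X)+h^2(\Oh_X).
\]
This bounds $\kappa$ and $h^1(\Oh_X)$.
\end{proof}

From now on we write $r=r(X)$. By Theorem~\ref{local}(3), $rL$ is Cartier
for every Weil divisor $L$. If $H\sim qL$, then $V=q^3L^3\ge q^3/r^3$. So the
Fano index is bounded, and Theorem~\ref{main}(1) is proved.

For very ampleness we need a lower bound for Seshadri constants at all
points of $X$.

\begin{prop}\label{seshadri}
For every curve $\Gamma\subset X$ and every $x\in\Gamma$, we have
$\mult_x\Gamma\le C\,(H\cdot\Gamma)$.
\end{prop}

\begin{proof}
We have $V\ge r^{-3}$, and every prime divisor has degree at least
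$1/(r^2V)$. By Lemma~\ref{frob}(2), there is a bounded $m$ with
$h^0(mH)>1+mr^2V$. If $D$ is an effective divisor of degree at most $m$
which contains $x$ but not $\Gamma$, then
\[
\mult_x\Gamma\le rD\cdot\Gamma\le rm\,(H\cdot\Gamma).
\]
So we assume that there is no such divisor.

Some member of $|mH|$ passes through $x$. Hence $\Gamma$ lies on a prime
divisor $S$ of degree at most $m$. There are at most $1+mr^2V$ integers
$j\ge0$ with $h^0(mH-jS)\ne0$. So for one of them, $L=mH-jS$ satisfies
$h^0(L)\ge h^0(L-S)+2$. Thus $|L|$ contains a pencil none of whose members
contains $S$. Some member $D$ of this pencil passes through $x$: either all
do, or $L$ is Cartier at $x$ and this is one linear condition. By our
assumption, $\Gamma\subset D$.

The Cartier divisors $A_1=rS$ and $A_2=rD$ have bounded degree and no common
component. The Koszul complex gives
\[
h^1(\Oh_\Gamma)\le h^1(\Oh_{A_1\cap A_2})\le
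h^1(\Oh_X)+h^2(-A_1)+h^2(-A_2)+h^3(-A_1-A_2).
\]
Let $A$ be a nonzero effective Cartier divisor of bounded degree. Then
$h^3(-A)=h^0(K_X+A)$ is bounded by Corollary~\ref{sections}, and $h^1(-A)$ is
bounded by Lemma~\ref{frob}(1). Also $\chi(-A)$ is bounded, by the
Riemann--Roch theorem on $\tX$ and Corollary~\ref{numbers}. Hence $h^2(-A)$
is bounded. It follows that $\mult_x\Gamma\le1+h^1(\Oh_\Gamma)\le C$, while
$H\cdot\Gamma\ge1/r$.
\end{proof}

We finish with the Frobenius argument of Musta\c{t}\u{a} and Schwede
\cite{MS}. For weak Fano 3-folds it was used at very general points in
\cite{Sat}.

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to prove (2) and the last assertion. By
Theorem~\ref{local}(1), there is a bounded $g$ such that the maximal ideal
of every closed point of $X$ has $g$ local generators. Let $x,y\in X$ be
closed points, possibly equal, and put $I=\m_x\m_y$. For $q=p^e$ we have
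$I^{gq}\subset I^{[q]}$.

Let $\nu\colon X'\to X$ be the blow-up of $I$, with $I\Oh_{X'}=\Oh(-E)$. For the
strict transform $\Gamma'$ of a curve $\Gamma$ we have
$E\cdot\Gamma'=\mult_x\Gamma+\mult_y\Gamma$. By Proposition~\ref{seshadri},
$C\nu^*H-E$ is nef. As $-E$ is $\nu$-ample, there is an absolute constant
$N$, divisible by $r$, such that $N\nu^*H-gE$ is ample.

Put $\mathcal L_q=\Oh_X((q-1)H+qNH)$. It is the twist of one of the
finitely many sheaves $\Oh_X(jH)$, $0\le j<r$, by $qNH$ and a nef Cartier
divisor. By Fujita's vanishing theorem on $X'$, we have
$H^1(X,I^{gq}\mathcal L_q)=0$ for $q\gg0$. So $H^0(\mathcal L_q)$ surjects
onto $\mathcal L_q/I^{[q]}\mathcal L_q$. By Theorem~\ref{local}(2), the
trace map
\[
\Fr^e_*\mathcal L_q\to\Oh_X(NH)
\]
is surjective. It sends $\Fr^e_*(I^{[q]}\mathcal L_q)$ into $I\Oh_X(NH)$.
Hence $H^0(NH)$ surjects onto $\Oh_X(NH)/I\Oh_X(NH)$ for all $x,y$. This
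means that $NH$ is very ample. We replace $N$ by a multiple so that (1)
also holds.

By Corollaries~\ref{sections} and~\ref{numbers}, $h^0(NH)$ is bounded, and
the Hilbert polynomial of $(X,NH)$ lies in a finite set. The last
assertion follows by taking the universal family over a finite union of
Hilbert schemes.
\end{proof}

We have not tried to compute $N$. We close with three questions which our
argument leaves open.

\smallskip
\emph{Question $1$.} Are $\Q$-Fano 3-folds bounded in characteristics $2$,
$3$ and $5$?

\smallskip
\emph{Question $2$.} Are canonical weak Fano 3-folds of arbitrary Picard
number bounded for every $p>5$, as they are over $\C$ \cite{KMMT}?

\smallskip
\emph{Question $3$.} Does $\chi(\Oh_X)=1$ hold for every $\Q$-Fano 3-fold of
characteristic $p>5$?

\section{Appendix: Index one covers}

Here we prove Theorem~\ref{local}. We follow the approach of Reid
\cite{Re} until we have a hypersurface and a condition on its Newton
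polyhedron. Then we read off the weights from Mori's classification over
$\C$ \cite{Mo}.

We localize $X$ at $P$, and write $\Oh=R_0$, $Y=\Spec R$, and $\m$ for the
maximal ideal of $R$. The map $Y^\circ\to X^\circ$ of punctured spectra is a
$\bmu_r$-torsor. By Theorem~\ref{known}(1), $R$ is Cohen--Macaulay. The
module $\omega_R=\operatorname{Hom}_\Oh(R,\omega_X)$ is generated by the
projection $\varpi\colon R\to R_{-1}=\omega_X$, which has weight $1$. So $R$ is
Gorenstein.

\begin{lemma}\label{isolated}
The generator of $\Oh_X(rH)_P$ can be chosen so that $Y^\circ$ is smooth.
\end{lemma}

\begin{proof}
If $p\nmid r$, the torsor is \'etale. Let $p\mid r$. Locally on the smooth
locus the torsor is given by $w^r=g$ with $g$ a unit. The form $\beta=dg/g$
is well defined, and the torsor is smooth where $\beta\ne0$. Changing the
generator by a unit $h$ replaces $\beta$ by $\beta+dh/h$. Take $h$ in the span
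of $1$ and the coordinates of an affine neighbourhood of $P$. At each
smooth point, $h\beta+dh=0$ imposes three independent linear conditions on
$h$. So for general $h$ the new form has only finitely many zeros.
\end{proof}

The next lemma replaces the computation of discrepancies on weighted
blow-ups. For an integer $i$, consider the $\Z/r$-graded ring
\[
\mathcal B=\bigoplus_{j\in\Z/r}t^{-ij/r}R_j[t^{\pm1}]\subset R[t^{\pm1/r}].
\]

\begin{lemma}\label{degen}
Let $\cS\subset\mathcal B$ be a finitely generated graded
$\Oh[t]$-subalgebra with $\cS[1/t]=\mathcal B$ and
$\m_P\subset t\cS\ne\cS$. Assume that $\cS$ is Gorenstein and that
$\omega_{\cS/k[t]}$ is generated by $t^{-A}\varpi$. Then $A>1$.
\end{lemma}

\begin{proof}
The ring $\cS$ is finite over $\cS_0$, and $\cS_0[1/t]=\Oh[t^{\pm1}]$. By
duality, $\omega_{\cS_0}$ is the part of weight $0$ of $\omega_\cS$, that is,
$\cS_{-1}\cdot t^{-A}\varpi\wedge dt$. It contains the dualizing module of the
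normalization of $\Spec\cS_0$. Let $E$ be a component of $\{t=0\}$ on this
normalization. Then some form $gt^{-A}\varpi\wedge dt$, with $g\in\cS_{-1}$,
has order $0$ along $E$. Now $g^r$ is regular along $E$, and $\varpi^r$
generates $\Oh_X(rK_X)$. So the discrepancy of $E$ satisfies
\[
a(E,X\times\A^1)\le A\ord_Et .
\]

The centre of $E$ is $(P,0)$. Take a resolution $W\to X$ on which the
preimage of $P$ is a divisor $\bigcup E_l$, with discrepancies $a_l>0$. The
centre of $E$ on $W\times\A^1$ lies in some $E_l\times\{0\}$, and the pair
$(W\times\A^1,W\times\{0\})$ is canonical. Hence
\[
a(E,X\times\A^1)=a(E,W\times\A^1)+\sum a_l\ord_E(E_l\times\A^1)>\ord_Et .
\qedhere
\]
\end{proof}

\begin{lemma}\label{double}
The ring $R$ has multiplicity at most $2$.
\end{lemma}

\begin{proof}
We may assume that $P$ is singular. Let $J=(f_1,f_2,f_3)$ be a minimal
reduction of $\m$. We first show that $\m^3\subset J$, by the argument of
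Lipman and Teissier \cite{LT}.

Let $Y'$ be the blow-up of $\m$. It is covered by three affine charts, on
which $f_1$, $f_2$, $f_3$ respectively generate $\m\Oh_{Y'}$. For $g\in\m^3$,
the \v{C}ech class of $g/f_1f_2f_3$ in $H^2(Y^\circ,\Oh)=H^3_\m(R)$ therefore
comes from $H^2(Y',\Oh)$. This class vanishes only if $g\in J$. So it is
enough to show that $H^2(Y',\Oh)\to H^2(Y^\circ,\Oh)$ is zero.

Take a resolution $h\colon W\to X$ which dominates $Y'/\bmu_r$ and is an
isomorphism over $X^\circ$. Put $N_j=\lfloor jh^*H\rfloor$. A local section of
$\Oh_{Y'}$ of weight $j$ has a regular $r$-th power, so it gives a local
section of $\Oh_W(N_j)$. Thus the part of weight $j$ of our map factors
through the first arrow of the exact sequence
\[
H^2(W,N_j)\to H^2(X^\circ,jH)\to H^3_{h^{-1}(P)}(W,N_j).
\]
The second arrow is Matlis dual to the inclusion
$H^0(W,K_W-N_j)\subset H^0(X,K_X-jH)$. This inclusion is an equality,
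because $K_W-N_j\ge h^*(K_X-jH)$. So the second arrow is injective and the
first is zero. Hence $\m^3\subset J$.

Suppose that the multiplicity $n=\dim R/J$ is at least $3$. Since $R/J$ is
Gorenstein, its Hilbert function is $(1,n-2,1)$. So $R$ has embedding
dimension $n+\dim R-2$. By Sally's theorem \cite{Sal}, a Gorenstein local
ring with this property has a Gorenstein associated graded ring. The
Hilbert series of $\gr_\m R$ is then $(1+(n-2)z+z^2)/(1-z)^3$, so its
canonical module is generated in degree $1$.

The ring $\cS=R[t,t^{-1}\m]$ has $\cS/t\cS=\gr_\m R$, and so it is Gorenstein.
With $\deg t=-1$, the module $\omega_{\cS/k[t]}$ is also generated in degree
$1$, hence by $t^{-1}\varpi$. This contradicts Lemma~\ref{degen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}$(1)$]
By Lemma~\ref{double}, $\widehat R=k[[x_1,\dots,x_4]]/(f)$, where the $x_l$
and $f$ are homogeneous, of weights $a_l$ and $e$. If $R$ is regular we
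take $f=x_4$ and $a_4=0$. The residue of $dx_1\wedge\dots\wedge dx_4/f$
generates the dualizing module, so $\sum a_l-e\equiv1\pmod r$.

The singularity is isolated by Lemma~\ref{isolated}, hence finitely
determined \cite{BGM}. The successive coordinate changes in the proof of
finite determinacy can be chosen homogeneous. So we may assume that $f$
is a polynomial. Being terminal depends only on the completion, so
Lemma~\ref{degen} applies to the localization of $k[x]/(f)$.

Let $\alpha\in\Z^4+\Z\cdot\frac1r(a_1,\dots,a_4)$ have positive coordinates,
and let $\alpha(f)$ be the least $\alpha$-weight of a monomial of $f$. Let
$\cS$ be generated over $\Oh[t]$ by the elements $x'_l=t^{-\alpha_l}x_l$. It
is a localization of the hypersurface ring
\[
k[x',t]\big/\bigl(t^{-\alpha(f)}f(t^{\alpha_1}x'_1,\dots,t^{\alpha_4}x'_4)\bigr).
\]
By adjunction and Lemma~\ref{degen},
\begin{equation}\label{newton}
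\alpha_1+\alpha_2+\alpha_3+\alpha_4-\alpha(f)>1 .
\end{equation}

Let $f_\C$ be a general complex polynomial with the same monomials as $f$,
and let $Y_\C$ be the germ of $\{f_\C=0\}$ at the origin. Having at most an
isolated singularity at the origin is an open condition on the space of
coefficients over $\Z$, so it holds for $Y_\C$. The fixed locus in $\A^4$ of
a nontrivial subgroup of $\bmu_r$ is a coordinate subspace. As $Y^\circ$ is a
torsor, this subspace is the origin or an axis on which $f\ne0$. So $\bmu_r$
acts freely on $Y_\C\setminus\{0\}$.

Since $f_\C$ is general, a toric resolution adapted to its Newton
polyhedron resolves $Y_\C/\bmu_r$. By \eqref{newton}, the divisors over the
origin on this resolution have positive discrepancy (see
\cite[\S4]{Re}). Thus $Y_\C/\bmu_r$ is a complex terminal singularity of
index $r$. By \cite{Mo} (see \cite[Theorem 6.1]{Re}), its type
$(a_1,\dots,a_4;e)$ is, up to order, $(a,-a,1,0;0)$ with $a$ prime to $r$, or
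$(1,3,1,2;2)$ with $r=4$. If $r>1$, the $x_4$-axis is fixed by a nontrivial
subgroup, so $x_1,x_2,x_3$ is a system of parameters. Finally, we replace
the $x_l$ by homogeneous elements of $R$ which approximate them.
\end{proof}

\begin{proof}[Proof of $(2)$]
As $\Oh$ is a direct summand of $R$, it is enough to show that $R$ is
$F$-pure. We may assume that $R$ is singular. By Fedder's criterion
\cite{Fe}, we have to show that $f^{p-1}\notin(x_1^p,\dots,x_4^p)$. This holds
if the quadratic part of $f$ has rank at least $2$, since then
$f=xy+g(z,w)$ in suitable coordinates.

If $r\ge5$, Mori's classification shows that $Y_\C/\bmu_r$ is of type $cA/r$.
So $f_\C$, and hence $f$, contains a quadratic monomial in $x_1,x_2,x_3$. None
of $x_1^2,x_2^2,x_3^2$ has weight $0$. Therefore the rank is at least $2$.

If $r\le4$, then $Y^\circ\to X^\circ$ is \'etale of degree less than $p$, so
$Y$ is terminal. Hence \eqref{newton} holds for all positive integral
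$\alpha$ in any system of coordinates. We may assume that
$f=x^2+g(y,z,w)$ with $\ord g\ge3$. Taking $\alpha=(2,1,1,1)$, we get
$\ord g=3$. If the cubic part of $g$ is not a cube, then some hyperplane
section has weighted initial form $x^2+y^2z$. Otherwise we may assume
$g=y^3+yg_1(z,w)+g_2(z,w)$. Taking $\alpha=(3,2,1,1)$, we get $\ord g_1\le3$
or $\ord g_2\le5$. Then some hyperplane section has weighted initial form
\[
x^2+y^3+z^4,\qquad x^2+y^3+yz^3\qquad\text{or}\qquad x^2+y^3+z^5 .
\]
These four polynomials satisfy Fedder's criterion for $p>5$. Hence so does
$f$.
\end{proof}

\begin{proof}[Proof of $(3)$]
A Weil divisor $L$ on $X$ is $\Q$-Cartier, so it defines a torsion line
bundle on the punctured spectrum of $\widehat R$. The Picard group of the
punctured spectrum of a three-dimensional local hypersurface over a field
is torsion free \cite{Dao}. So this bundle is trivial. Taking sections, we
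see that $\bigoplus_j\Oh_X(L+jH)$ and $\bigoplus_j\Oh_X(jH)$ become
isomorphic over $\widehat\Oh$. By the Krull--Schmidt theorem,
$\Oh_X(L)_P\simeq\Oh_X(jH)_P$ for some $j$.
\end{proof}

\begin{thebibliography}{KMMT}

\bibitem[ABL]{ABL} E. Arvidsson, F. Bernasconi and J. Lacini, \emph{On the
Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive
characteristic}, Compos. Math. \textbf{158} (2022).

\bibitem[BK]{BK} F. Bernasconi and J. Koll\'ar, \emph{Vanishing theorems for
threefolds in characteristic $p>5$}, Int. Math. Res. Not. (2023).

\bibitem[BT]{BT} F. Bernasconi and H. Tanaka, \emph{On del Pezzo fibrations
in positive characteristic}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[Bi]{Bi} C. Birkar, \emph{Singularities of linear systems and
boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BW]{BW} C. Birkar and J. Waldron, \emph{Existence of Mori fibre
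spaces for 3-folds in char $p$}, Adv. Math. \textbf{313} (2017).

\bibitem[BGM]{BGM} Y. Boubakri, G.-M. Greuel and T. Markwig,
\emph{Invariants of hypersurface singularities in positive characteristic},
Rev. Mat. Complut. \textbf{25} (2012).

\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of
singularities of threefolds in positive characteristic I, II}, J. Algebra
\textbf{320} (2008) and \textbf{321} (2009).

\bibitem[Dao]{Dao} H. Dao, \emph{Picard groups of punctured spectra of
dimension three local hypersurfaces are torsion-free}, Compos. Math.
\textbf{148} (2012).

\bibitem[Das]{Das} O. Das, \emph{On the boundedness of anti-canonical
volumes of singular Fano 3-folds in characteristic $p>5$}, Int. Math. Res.
Not. (2021).

\bibitem[Ek]{Ek} T. Ekedahl, \emph{Foliations and inseparable morphisms},
Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987).

\bibitem[Fe]{Fe} R. Fedder, \emph{$F$-purity and rational singularity},
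Trans. Amer. Math. Soc. \textbf{278} (1983).

\bibitem[GNT]{GNT} Y. Gongyo, Y. Nakamura and H. Tanaka, \emph{Rational
points on log Fano threefolds over a finite field}, J. Eur. Math. Soc.
\textbf{21} (2019).

\bibitem[HW]{HW} C. Hacon and J. Witaszek, \emph{On the rationality of
Kawamata log terminal singularities in positive characteristic}, Algebr.
Geom. \textbf{6} (2019).

\bibitem[HX]{HX} C. Hacon and C. Xu, \emph{On the three dimensional minimal
model program in positive characteristic}, J. Amer. Math. Soc. \textbf{28}
(2015).

\bibitem[Ji]{Ji} X. Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing
for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Boundedness of $\Q$-Fano threefolds},
Contemp. Math. \textbf{131}, Part 3 (1992).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.

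\bibitem[KMMT]{KMMT} J. Koll\'ar, Y. Miyaoka, S. Mori and H. Takagi,
\emph{Boundedness of canonical $\Q$-Fano 3-folds}, Proc. Japan Acad. Ser. A
\textbf{76} (2000).

\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive
characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[LT]{LT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings
and a theorem of Brian\c{c}on--Skoda about integral closures of ideals},
Michigan Math. J. \textbf{28} (1981).

\bibitem[Liu]{Liu} J. Liu, \emph{Boundedness of Fano threefolds in large
characteristic}, three preprints, November 2026, as cited in \cite{Ji}.

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. \textbf{124} (1986).

\bibitem[Mo]{Mo} S. Mori, \emph{On 3-dimensional terminal singularities},
Nagoya Math. J. \textbf{98} (1985).

\bibitem[MS]{MS} M. Musta\c{t}\u{a} and K. Schwede, \emph{A Frobenius variant
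of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem[Re]{Re} M. Reid, \emph{Young person's guide to canonical
singularities}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987).

\bibitem[Sal]{Sal} J. Sally, \emph{Tangent cones at Gorenstein
singularities}, Compos. Math. \textbf{40} (1980).

\bibitem[Sat]{Sat} K. Sato, \emph{Boundedness of weak Fano threefolds with
fixed Gorenstein index in positive characteristic}, arXiv:2403.02596.

\bibitem[Ta1]{Ta1} H. Tanaka, \emph{Minimal model program for excellent
surfaces}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[Ta2]{Ta2} H. Tanaka, \emph{105 families of Fano threefolds in
positive characteristic}, arXiv:2609.27942.

\end{thebibliography}

\end{document}
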